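\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\AAA}{\mathfrak A}
\newcommand{\RR}{\mathbb R}
\newcommand{\s}{\mathrm s}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}

\title{Saturation of the Mazur bound and the spin Drude weight\\ of the $XXZ$ chain at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

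\begin{document}
\maketitle

\begin{abstract}
We determine the spin Drude weight of the infinite $XXZ$ spin 1/2 chain in zero field, for every anisotropy $\Delta$ and every non-zero temperature. It vanishes for $|\Delta|\ge1$ and is strictly positive for $|\Delta|<1$. At commensurate anisotropies we prove that the Mazur-type inequality of Ilievski and Prosen becomes an equality for an explicit family of quasi-local charges, and we evaluate it. At incommensurate anisotropies the Drude weight is the limit of these values. In particular, the fractal infinite-temperature bound of Prosen and Ilievski is exact, as they conjectured. No use is made of the Bethe ansatz or of hydrodynamic assumptions. Instead we scatter auxiliary spins through the Gibbs state and show that every conserved vector defines a positive superharmonic function of their spectral parameters.
\end{abstract}

\section{Introduction}

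\subsection{The problem}

Mazur's inequality \cite{Mazur} bounds the persistent part of an autocorrelation function from below in terms of conservation laws. Ilievski and Prosen \cite{IP} proved it for infinite quantum chains, with the thermodynamic limit taken before the long-time limit. For a current density $j$ and the Gibbs state $\omega$ at inverse temperature $\beta$, put
\begin{equation}
c(t)=\sum_{r\in\mathbb Z}\omega(j_r\tau_t(j_0)),\qquad \bar c=\lim_{t\to\infty}\frac1{2t}\int_{-t}^tc(s)\,ds,\qquad D_\beta=\frac\beta2\,\bar c .
\end{equation}
Under two hypotheses on time averages, their Theorems 1 and 2 identify $D_\beta$ with the Drude weight and state that
\begin{equation}\label{mazur}
\bar c\ \ge\ \sum_{k,l}w_k(\mathbf U^{-1})_{k,l}\,w_l
\end{equation}
for any finite set of almost-conserved quantities. Here $w_k$ are their overlaps with the current and $\mathbf U$ is their covariance matrix. Doyon \cite{Doyon} later showed that $\bar c$ always exists and is given by a projection on the abstract space of \emph{all} conserved vectors. That result does not tell whether a given list of charges is complete, so it leaves open whether \eqref{mazur} is sharp.

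The main application of \eqref{mazur} is the spin current of the $XXZ$ chain,
\begin{equation}
H=\sum_rh_r,\quad h_r=\sigma^x_r\sigma^x_{r+1}+\sigma^y_r\sigma^y_{r+1}+\Delta\sigma^z_r\sigma^z_{r+1},\quad j_r=2(\sigma^x_r\sigma^y_{r+1}-\sigma^y_r\sigma^x_{r+1}).
\end{equation}
The standard local charges are orthogonal to it \cite{ZNP}. For $\Delta=\cos(\pi l/m)$ there are quasi-local charges which are not \cite{Prosen,PI,Periodic}. The best resulting bound at $\beta=0$ was found by Prosen and Ilievski \cite{PI}, who conjectured that it is saturated. A formula for all temperatures has been derived from the thermodynamic Bethe ansatz and from generalized hydrodynamics \cite{Zotos,IDN,Urichuk}. These derivations assume the string hypothesis or the completeness of the charges, as do the arguments for $\bar c=0$ at $|\Delta|\ge1$ \cite{IDN,Carmelo}; see the review \cite{Review}. To our knowledge, the value of $\bar c$ has not been established at any non-zero temperature for any $\Delta\ne0$. The missing part is an upper bound.

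\subsection{Summary of the main results}

We supply this upper bound. For every $\beta$ we prove the following.
\begin{itemize}
\item If $|\Delta|\ge1$, then $\bar c=0$ (Theorem \ref{T1}).
\item If $\Delta=\cos(\pi l/m)$, the supremum of \eqref{mazur} over an explicit family of charges \emph{equals} $\bar c$, and is given by the static formula \eqref{formula} (Theorem \ref{T1}).
\item At the remaining points of $(-1,1)$, $\bar c$ is the limit of its commensurate values. It is positive on all of $(-1,1)$ (Theorem \ref{T2}).
\end{itemize}

The idea is as follows. An auxiliary spin with a unitary Lax operator, which we call a \emph{carrier}, can be dragged through the Gibbs state. This defines a unitary operator which fixes the conserved part of the current, and a non-negative quadratic form which measures the flux transported. Pairs of carriers with complex conjugate spectral parameters are again unitary, within a strip. The flux is harmonic in the strip. At its edge the pair decomposes according to the fusion rules, and Julia's lemma turns this into an inequality. The flux is thus superharmonic for a Markov process on a union of strips, and the Drude weight can be read off from the Green function of that process.

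Section \ref{S2} introduces the carriers. Section \ref{S3} contains the main theorem and its proof, and section \ref{S4} extends it to incommensurate anisotropies. Section \ref{S5} evaluates the result at infinite temperature, and section \ref{S6} discusses its scope.

Several ingredients have antecedents. The Hilbert space of extensive observables is that of \cite{Doyon}. Currents were expressed through auxiliary spaces in \cite{Pozsgay}, and through carriers, for the box-ball system, in \cite{KMP}. Lemma \ref{Lac} adapts the scattering theory of \cite{KM}. The organization of fusion by continued fractions is that of \cite{KSS}. Equation \eqref{kms} and Lemma \ref{Lgreen} have Bethe ansatz counterparts in \cite{Urichuk}.

\section{Preliminaries}\label{S2}

\subsection{The Gibbs state and extensive observables}

Let $\AAA$ be the quasi-local algebra, $S$ the shift, $\tau_t$ the dynamics and $\omega$ the unique KMS state (the trace if $\beta=0$). We allow all $\beta\in\RR$. Rotating every other spin maps $(\beta,\Delta)$ to $(-\beta,-\Delta)$ and preserves $\bar c$, so we may assume $\Delta>-1$. Put $\|f\|_\omega^2=\omega(f^*f)$. The letters $K<\infty$ and $\theta<1$ denote constants that may change from line to line. We use the following known facts.
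\begin{itemize}
\item[(G1)] For local $f$, $\tau_z(f)$ is entire in $z$. For bounded $z$ it is within $Ke^{-r}\|f\|$ of an operator supported at distance at most $r$ from $\operatorname{supp}f$. The Dyson series $E_W=e^{-\beta(H+W)}e^{\beta H}$ of a local, possibly matrix-valued $W$ converges. It and its inverse have tails of the same kind, with constants depending on $W$ only through its norm and support \cite{Araki}.
\item[(G2)] $|\omega(fg)-\omega(f)\omega(g)|\le K\theta^r\|f\|\|g\|$ if $f,g$ live on intervals at distance $r$ \cite{Araki}. Both (G1) and (G2) hold for finite open chains too, uniformly in the length and locally uniformly in $(\beta,\Delta)$ \cite{Araki,BCP,BC}.
\item[(G3)] The reduced density matrices of two such intervals obey $\|\rho_{12}(\rho_1\otimes\rho_2)^{-1}-1\|\le K\theta^r$ \cite[Prop.~8.1]{BCP}. Hence (G2) also holds with $\|f\|_\omega\|g\|_\omega$ on the right.
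\item[(G4)] By (G1) at $\beta/2$, a Hermitian local perturbation changes the Gibbs state by at most a factor $K$ in either direction. Removing a bond gives $K^{-1}\omega\le\omega|_{\le0}\otimes\omega|_{\ge1}\le K\omega$.
\end{itemize}

Let $(\cK,\Omega)$ be the GNS space of $\omega$. We write $f$ for $f\Omega$, and $S,\tau_t$ also for the implementing unitaries. Let $\cG_r$ be the closure of $\AAA_{\le r}\Omega$, $P_r$ the projection on it, and $\mathfrak h=\cG_1\ominus\cG_0$. By (G3), $\Omega^\perp=\bigoplus_{r}S^r\mathfrak h$. To $Y=c\,\Omega+\sum_rS^rY_r$ we associate $\hat Y(\zeta)=\sum_r\zeta^rY_r$. Then $\cG_0^\perp$ is the Hardy space $H^2(\mathfrak h)$.

\begin{definition}
A vector $Y=\sum_rf_r$ with $f_r\in\AAA_{[-r,r]}$ and $\|f_r\|_\omega\le K\theta^r$ is called \emph{quasi-local}. By (G3), $\hat Y$ is then holomorphic near the unit circle. Whenever this holds we put $[Y]=\hat Y(1)$, so that
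\[
\langle[Y],[Y']\rangle=\sum_r\big(\langle Y,S^rY'\rangle-\langle Y,\Omega\rangle\langle\Omega,Y'\rangle\big).
\]
The closure $\mathcal H\subset\mathfrak h$ of the vectors $[f]$, with $f$ local, carries the unitary group $[f]\mapsto[\tau_tf]$. A \emph{charge} is a quasi-local $Y$ for which $[Y]$ is invariant under this group.
\end{definition}

Since $c(t)=\langle[j],[\tau_tj]\rangle$, the spectral theorem shows that both hypotheses of \cite{IP} hold automatically. As in \cite{Doyon},
\begin{equation}\label{ergodic}
\bar c=\|v\|^2=\inf_T\Big\|\frac1T\int_0^T[\tau_sj]\,ds\Big\|^2,\qquad v:=\lim_{T\to\infty}\frac1T\int_0^T[\tau_sj]\,ds .
\end{equation}
The right side of \eqref{mazur} is the squared norm of the projection of $v$ on the real span of the chosen charges. By (G1), (G2) and \eqref{ergodic}, $\bar c$ is \emph{upper semicontinuous} in $(\beta,\Delta)$. The vectors $v$ and $M:=[\sigma^z]$ are odd under the spin flip, and $[h]$ is even.

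\subsection{Carriers}

Write $\Delta=\cos\gamma$, with $\gamma\in(0,\pi)$ if $|\Delta|<1$ and $\gamma$ imaginary if $\Delta\ge1$. Put $\s(w)=\sin\gamma w/\sin\gamma$ and $\lambda=2\sin\gamma/\gamma$, with the limiting values $w$ and $2$ at $\gamma=0$. On the span of $e_0,\dots,e_{d-1}$ let $\Sigma e_j=(d-1-2j)e_j$ and define the entries of a $2\times2$ matrix $\mathsf L(z)$ by
\begin{equation}\label{lax}
\begin{aligned}
\mathsf L_{\up\up}e_j&=\s(iz+\tfrac\delta2-j)e_j,&\qquad \mathsf L_{\up\dn}e_{j-1}&=g_je_j,\\
\mathsf L_{\dn\dn}e_j&=\s(iz-\tfrac\delta2+j+1)e_j,& \mathsf L_{\dn\up}e_j&=g_je_{j-1},\qquad g_j^2=\s(j)\s(\delta-j).
\end{aligned}
\end{equation}
For $\delta=d=2$ this is the six-vertex matrix $R(z)$. Whenever $g_d=0$, it obeys the usual $RLL$ relation with $R$, and
\begin{equation}\label{inv}
\mathsf L(z)\mathsf L(-z)=\mathsf c(z)^2:=\s(\tfrac\delta2+iz)\s(\tfrac\delta2-iz).
\end{equation}

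\begin{definition}
A \emph{carrier} is a finite-dimensional space $C$, graded by an operator $\Sigma$, with an invertible holomorphic solution $L(t)\in\End(C\otimes\mathbb C^2)$ of the $RLL$ relation near $t=0$ which commutes with $\Sigma+\sigma^z$. We write $L=L(0)$, $\dot L=L'(0)$, and ignore constant factors in $L$. The carrier $C\otimes C'$ has Lax operator $L_CL_{C'}$.

A carrier is \emph{admissible} if $L(t)$ is unitary for real $t$, $\Sigma$ is Hermitian with a simple top eigenvector $e$, and $L_{\up\up}$ has spectral radius less than $1$ on $e^\perp$.
\end{definition}

Products of admissible carriers are admissible, because $L_{\up\up}$ is block triangular on them. An admissible carrier is irreducible, because $L_{\up\up}$ is unitary on the top weight space of any graded submodule. We also use the standard highest weight principle \cite{Tarasov}: two irreducible carriers are isomorphic if $\Sigma$, $L_{\up\up}(t)$ and $L_{\dn\dn}(t)$ have the same eigenvalues on their top vectors.

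Our carriers are labelled by \emph{nodes}. Let $|\Delta|<1$ and $\varpi=\pi/\gamma$. For $a=(p,d)\in\mathbb Z^2$ put $\epsilon_a=d-p\varpi$. Start from the pair of \emph{trivial} nodes $(0,1)$, $(1,1)$, and set $w_{(0,1)}=\varpi-1$, $w_{(1,1)}=1$. Given a pair $\{b,b'\}$, labelled so that $|\epsilon_b|\le|\epsilon_{b'}|$, form the node $a=b+b'$ and put $w_a=|\epsilon_b|$. Continue with the pair $\{a,b\}$, so that the next node is $a+b$. The first node $o=(1,2)$ is the \emph{root}. This is Euclid's algorithm. It stops, at a \emph{final} node $(l,m)$ with $\epsilon_a=0$, exactly when $\gamma=\pi l/m$.

Throughout, $b,b'$ are the parents of $a$, and $d,k,k'$ are the second coordinates of $a,b,b'$. The numbers $\epsilon_b,\epsilon_{b'}$ have opposite signs, and induction gives
\begin{equation}\label{euclid}
|\epsilon_a|<|\epsilon_{b'}|\le w_b,\qquad |\epsilon_a|+w_a<\varpi,\qquad k|\epsilon_{b'}|+k'|\epsilon_b|=\varpi .
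\end{equation}
Expanding in the basis $b,b'$ shows also that $\operatorname{dist}(j,\varpi\mathbb Z)\ge w_a$ for $0<j<d$.

Let $V_a(z)$ be the carrier $L(t)=(\mathsf L/\mathsf c)(z+t+i(p-1)\varpi/2)$ with $\delta=d$, and let
\[
C_a(z)=V_a(z)\otimes V_a(\bar z).
\]
At a final node, let $N(x,\eta)$ be defined like $V_a(x)$, but with $\delta=m+2\eta$. For $\Delta\ge1$ the nodes are the integers $a=d\ge1$, with root $2$, and we put $\epsilon_a=d$, $b=1$, $b'=d-1$, $w_a=1$. There is then no shift of $z$ and no final node. The letters $x,y$ always denote real spectral parameters.

\begin{lemma}\label{Lcar}
Let $a$ be a non-trivial node.

(a) $V_a(x)$ is admissible. The carrier $C_a(z)$ is defined for $|\Im z|\le w_a/2$. In the open strip it is similar to an admissible carrier, by a similarity continuous in $z$.

(b) If $a$ is not final, $C_a(x\pm iw_a/2)$ has the composition factors $V_{a+b}(x)\otimes V_{b'}(x)$ and $C_b(x+i\epsilon_a/2)$.

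(c) If $a$ is final, $N(x,\eta)$ is admissible for $|\eta|<w_a/2$. Its spin flip is $N(x,-\eta)$, and $N(x,\eta)\otimes N(x,-\eta)\cong C_a(x+i\eta)$. The carrier $N(x,\epsilon_b/2)$ is the direct sum of $V_b(x)$ and $V_{b'}(x)$, with $\Sigma$ shifted by $k'$ and $-k$ respectively, and with $L$ possibly multiplied by $\sigma^z$.
\end{lemma}

\begin{proof}
We write the proof for $|\Delta|<1$. For $\Delta\ge1$ all $g_j^2$ are positive, $\mathsf c\neq0$ for $|\Im z|<d/2$, and the rest is unchanged.

(a) No fraction with denominator below $d$ lies strictly between the parents of $p/d$. Hence $\lfloor j\gamma/\pi\rfloor=\lfloor jp/d\rfloor$ for $0<j<d$, and $g_j^2$ has the sign $(-1)^{p-1}$. Together with \eqref{inv} this gives $L_z^*=L_{\bar z}^{-1}$ for the Lax operator $L_z$ of $V_a(z)$. As $g_j\ne0$, $V_a(x)$ is admissible. The zeros of $\mathsf c$ have $|\Im z|\ge(\varpi-|\epsilon_a|)/2>w_a/2$.

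Next we follow \cite{Tarasov}. Suppose that $\sum_jc_j\,e_j\otimes e_{r-j}\in V_a(z_1)\otimes V_a(z_2)$, with $r\ge1$, is annihilated by $L_{\dn\up}(t)$ for all $t$. This is a two-term recursion for $c_j$. It has a non-zero solution only if $r<d$ and its two coefficients are proportional as functions of $t$, which means $i(z_1-z_2)\equiv d-r$ modulo $\varpi$. This is impossible for $|z_1-z_2|<w_a$. So every non-zero graded submodule contains the top vector. The transposed statement says that this vector is cyclic. Thus $C_a(z)$ is irreducible in the open strip.

By the highest weight principle there is a unique isomorphism $G:C_a(z)\to C_a(\bar z)$ fixing the top vector. The intertwining relation reads $L^*GL=G$. By uniqueness, $G$ is Hermitian and continuous in $z$, and equals $1$ for real $z$. Being invertible, it is positive, and $G^{1/2}LG^{-1/2}$ is unitary.

The eigenvalues of $L_{\up\up}$ on $C_a(z)$ are the products $\phi_j(z)\phi_{j'}(\bar z)$ of those on the factors. Their moduli are at most $1$, and are the moduli of the holomorphic functions $\phi_j(z)\overline{\phi_{j'}(\bar z)}$. For $(j,j')\ne(0,0)$ they are less than $1$ on the real axis. By the maximum principle they are less than $1$ in the open strip.

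(b) For generic $\gamma$ and $0<k<d$, the product of two $d$-dimensional modules \eqref{lax} with parameters $z\pm ik/2$ has two composition factors \cite{CP}. One is the product of the modules of dimensions $d\pm k$ with parameter $z$. The other is the product of two $k$-dimensional modules with parameters $z\pm id/2$. The corresponding identity for traces, the $T$-system \cite{KSS}, extends to all $\gamma$ by continuity. The products of the factors $\mathsf c^2$ agree for the three modules. Since $z\mapsto z+i\varpi$ changes \eqref{lax} only by a sign and a diagonal similarity, this is (b).

(c) No $g_j$ with $0<j<m$ vanishes for $|\eta|<w_a/2$, so admissibility follows as in (a). The isomorphism follows from the highest weight principle (compare \cite{MLP}). The flip and the splitting at $g_k=0$ are read off from \eqref{lax}, using $m=l\varpi$.
\end{proof}

\subsection{The chain with an impurity}

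Let $L_r$ act on $C$ and site $r$. Differentiating the $RLL$ relation gives Sutherland's equation $[h_1,L_2L_1]=-i\lambda(L_2\dot L_1-\dot L_2L_1)$. Define
\begin{equation}
\xi=-i\lambda L_1^{-1}\dot L_1,\qquad W=L_1^{-1}h_0L_1-h_0+\xi,
\end{equation}
and $U_r=L_r\cdots L_1$, $U_{-r}=(L_0\cdots L_{1-r})^{-1}$ for $r\ge0$. Sutherland's equation says that
\begin{equation}\label{move}
U_r(H+W)U_r^{-1}=H+S^rW .
\end{equation}
So $H+W$ describes the carrier as an impurity between sites $0$ and $1$, and $U_r$ moves it. Put
\begin{equation}
\Lambda_C=(\omega\otimes\Tr)(E_W),\qquad \omega_C(Y)=\Lambda_C^{-1}(\omega\otimes\Tr)(YE_W).
\end{equation}
The number $\Lambda_C$ is the limiting ratio of the partition functions with and without the impurity.

For admissible $C$, $\omega_C$ is the unique KMS state of $H+W$, and $|\log(\Lambda_C/\dim C)|\le|\beta|\,\|W\|$. By \eqref{move}, the automorphism $\alpha=L_1^{-1}S(\cdot)L_1$ of $\AAA\otimes\End C$ commutes with the dynamics and preserves $\omega_C$. Sending the carrier to infinity gives two embeddings
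\[
\iota_\pm(f)=\lim_{r\to\pm\infty}U_r^{-1}fU_r ,
\]
where the sequence is eventually constant for local $f$. They intertwine $S$ with $\alpha$, and they intertwine the two dynamics. Uniqueness of the KMS state gives $\omega_C\circ\iota_\pm=\omega$. Note that $\iota_+$ is the identity on $\AAA_{\le0}$, and $\iota_-$ is the identity on $\AAA_{\ge1}$.

We record four further properties.
\begin{itemize}
\item[(I1)] Let $Y$ be built from local observables and $L^{\pm1},\dot L,\Sigma$. Then $(\omega\otimes\Tr)(YE_W)$ is holomorphic in $L,\dot L$, invariant under similarity, and additive over composition factors. This holds term by term in the Dyson series.
\item[(I2)] $\Lambda_{C\otimes C'}=\Lambda_C\Lambda_{C'}$. Indeed, by \eqref{move} we may move $C'$ far to the right without changing the partition function, and then use (G1) and (G2).
\item[(I3)] $\partial_\beta\log\Lambda_C=-\omega_C(\xi)$. In a finite chain the left side is minus the difference of the mean energies. The contribution of bond $r$ is $O(\theta^{|r|})$ by (G1) and (G2). In the limit only $\xi$ survives, because $\omega_C\circ\iota_\pm=\omega$.
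\item[(I4)] A one-dimensional carrier whose $L$ is a constant rotation about the $z$ axis has $\Lambda=1$, since the rotation can be gauged away. For $|\Delta|\le1$ our carriers tend to sums of these as $x\to\pm\infty$. Hence $\Lambda_C\to\dim C$. For $|\Delta|<1$ this convergence is exponential, also after differentiation in $x$ or $\beta$.
\end{itemize}
By (I1), (I2) and Lemma \ref{Lcar}, $\Lambda_{C_a(z)}>0$ on the closed strip. Thus $\log\Lambda_{C_a(z)}$ is harmonic there, and (I3) extends to complex $z$. We define the weights
\begin{equation}
n_a(x)=\frac{\Lambda_{V_{a+b}(x)}\Lambda_{V_{b'}(x)}}{\Lambda_{C_a(x+iw_a/2)}},\qquad\text{or}\qquad n_a(x)=\frac{\Lambda_{V_b(x)}}{\Lambda_{V_b(x)}+\Lambda_{V_{b'}(x)}}\quad\text{if $a$ is final.}
\end{equation}
Each is bounded away from $0$ and $1$. At $\beta=0$ they are the constants $n_a^0=1-k^2/d^2$ and $n^0_a=k/m$.

\section{Saturation of the Mazur inequality}\label{S3}

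\begin{theorem}\label{T1}
Let $\beta\in\RR$.

(i) If $|\Delta|\ge1$, then $\bar c=0$.

(ii) Let $\gamma=\pi l/m\in(0,\pi)$ with $l,m$ coprime. For $x\in\RR$ and $|\eta|<\varpi/2m$, the carrier $N(x,\eta)$ defines a charge
\[
Y_{x,\eta}=\lim_{r\to\infty}\tr_C(U_r\,\xi\,U_r^{-1}),
\]
where $\tr_C$ is the normalized partial trace. The vector $v$ lies in the closed real span of the $[Y_{x,\eta}]$. Thus $\bar c$ is the supremum of the bound \eqref{mazur} over finite sets of these charges.

(iii) In this case, with $n$ the weight of the final node,
\begin{equation}\label{formula}
\bar c=\frac{\lambda m^2}{\pi\beta^2}\int_{\RR}\frac{(\partial_xn)^2}{|\partial_\beta n|}\,dx .
\end{equation}
At $\beta=0$ the formula holds with $\beta^{-1}\partial_xn$ replaced by $\partial_x\partial_\beta n$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Scattering of a carrier}

Let $\cK_C$ be the GNS space of $\omega_C$, and let $|\cdot|$ be the GNS norm of $\omega\otimes\tr$.

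\begin{lemma}\label{Lac}
For admissible $C$ the maps $\iota_\pm$ extend to unitaries $\cK\to\cK_C$. For local $Y$,
\begin{equation}\label{moller}
\iota_\pm^{-1}Y=\lim_{r\to\pm\infty}\Phi^r(Y),\qquad\Phi^r(Y):=\tr_C(U_rYU_r^{-1}).
\end{equation}
For $Y\in\AAA_{\le0}\otimes\End C$ and $r\geq0$ we have $\|\Phi^{r+1}(Y)-\Phi^r(Y)\|_\omega\le K\theta^r|Y|$. This bound persists when $L$ is replaced by any matrix close enough to it.
\end{lemma}

\begin{proof}
We treat $\iota_+$, the other case being its mirror image. For $\phi\in C$, the vector $U_\ell^{\pm1}(\phi\otimes\up^\ell)$ is within $\delta_\ell\|\phi\|$ of $e\otimes(\mathbb C^2)^{\otimes\ell}$, where $\delta_\ell\to0$. Indeed, the remainder is a sum over polynomially many spin configurations, and each term contains a long power of $L_{\up\up}$ or $L_{\up\up}^*$ on $e^\perp$.

Let $\Pi$ project on $\up^{2\ell}$ in $[1,2\ell]$, and write $U_{2\ell}=U''U'$ for the two halves. For $A\in\End C$, apply in turn $U_{2\ell}^{-1}$, $A$, $U'$ and $U''$. Up to errors $O(\delta_\ell)$ and a phase,
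\[
\phi\otimes\up^\ell\otimes\up^\ell\ \mapsto\ e\otimes\up^\ell\otimes\psi_\phi\ \mapsto\ Ae\otimes\up^\ell\otimes\psi_\phi\ \mapsto\ e\otimes\chi_A\otimes\psi_\phi\ \mapsto\ \phi\otimes\chi_A\otimes\up^\ell .
\]
The result acts trivially on $\phi$. So $A\,\iota_+(\Pi)$ is within $K\delta_\ell\|A\|$ of $\iota_+(\AAA)$ in operator norm. For large $r$, a local $Y$ is a sum of $(\dim C)^2$ terms $\iota_+(f)\alpha^r(A)$ with $\|f\|\|A\|\le\|Y\|$. Hence $Y\Pi_r$ is within $K\delta_\ell\|Y\|$ of $\iota_+(\AAA)$, where $\Pi_r=\iota_+(S^r\Pi)$.

The algebra $\iota_+(\AAA)''$ is invariant under the modular group. So there is an $\omega_C$-preserving conditional expectation $\mathbb E$ onto it \cite{Takesaki}. For $Z=Y-\mathbb EY$ we get $\|Z\Pi_r\|\le K\delta_\ell\|Y\|$. By the KMS condition,
\[
\omega_C\big(Z^*Z\,\iota_+S^r(\Pi\,\tau_{i\beta}\Pi)\big)=\omega_C(\Pi_rZ^*Z\Pi_r)\le K\delta_\ell^2\|Y\|^2\,\omega(\Pi).
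\]
As $r\to\infty$, $S^r$ tends weakly to the projection on $\Omega$, so the left side tends to $\omega_C(Z^*Z)\,\omega(\Pi)$. Since $\omega(\Pi)>0$ and $\ell$ is arbitrary, $Z=0$. Thus $\iota_+$ is onto.

Put $Y_r=(1-\tr_C)(U_rYU_r^{-1})$. By surjectivity, \eqref{move} and (G4), $|Y_r|\to0$, which gives \eqref{moller}. For $Y\in\AAA_{\le0}\otimes\End C$, expand $Y_r=\sum_Af_A\otimes A$ in an orthonormal basis of traceless matrices, with $f_A\in\AAA_{\le r}$. Then $Y_{r+\ell}=\sum_Af_A\,S^r(A_\ell)$, and (G4) gives
\[
|Y_{r+\ell}|\le K\max_A|A_\ell|\;|Y_r| .
\]
Fix $\ell$ for which the prefactor is less than $1/2$. This is an open condition on $L$. Finally, $\Phi^{r+1}(Y)-\Phi^r(Y)=\tr_C(L_{r+1}Y_rL_{r+1}^{-1})$.
\end{proof}

The unitary $\cE_C=\iota_+^{-1}\iota_-$ on $\cK$ commutes with $S$ and $\tau_t$. On $\AAA_{\ge1}$ it is the limit of the maps $\Phi^r$, which are uniformly bounded there by (G4). Since $\Phi^r_{C\otimes C'}=\Phi^r_C\Phi^r_{C'}$, we have $\cE_{C\otimes C'}=\cE_C\cE_{C'}$.

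By \eqref{moller}, $\cE_C\cG_0$ is the closure of $\iota_+^{-1}(\AAA_{\le0}\otimes\End C)$, and it contains $\cG_0$. Hence $\cE_C$ acts on $\hat Y$ as multiplication by an inner function $\Theta_C(\zeta)$. By Lemma \ref{Lac} its Taylor coefficients decay exponentially in norm, so $\Theta_C$ is holomorphic on the closed disc.

The model space $\cE_C\cG_0\ominus\cG_0=H^2\ominus\Theta_CH^2$ has the reproducing kernel $(1-\Theta_C(\zeta)\Theta_C(\zeta')^*)/(1-\zeta\bar\zeta')$. Denote by $\mathrm{ev}$ the evaluation at $\zeta=1$ on this space. Then
\begin{equation}\label{flux}
A_C:=\mathrm{ev}\,\mathrm{ev}^*=\Theta_C'(1)\Theta_C(1)^*\ge0 .
\end{equation}
Let $\cQ\subset\mathfrak h$ be the space of vectors fixed by $\Theta_C(1)$ for every admissible $C$. On $\cQ$ we define the \emph{flux form}
\[
e_C(u,u')=\Re\langle u,A_Cu'\rangle,\qquad e_C(u)=e_C(u,u).
\]
It is additive: $e_{C\otimes C'}=e_C+e_{C'}$. It vanishes for one-dimensional carriers, for which $\Theta_C$ is constant. For $V_o(0)$, $L$ is the permutation and $\cE=S$, so $e_{V_o(0)}(u)=\|u\|^2$.

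\subsection{Conserved vectors}

Let $(q,\xi^q)$ stand for $(\sigma^z_1,\Sigma)$ or $(h_1,\xi)$. Put $Y^q_C=\iota_+^{-1}\xi^q$, which is quasi-local by Lemma \ref{Lac}, and $X_C=[Y^h_C]$.

\begin{lemma}\label{Lcons}
The vectors $M$, $[h]$, $v$ and $X_C$ belong to $\cQ$, and $Y^h_C$ is a charge. For $u\in\cQ$,
\begin{gather}
e_C(u,[q])=\Re\langle u,[Y^q_C]\rangle,\qquad \partial_y\,e_{V_o(y)}(u,M)\big|_{y=0}=-\lambda^{-1}\Re\langle u,[j]\rangle,\label{root}\\
\beta\langle X_C,[j]\rangle=-\lambda\,\partial_t\,\omega_C(\Sigma),\label{kms}
\end{gather}
where $\partial_t$ shifts the spectral parameter. With $q_r=S^{r-1}q$, and a semicolon denoting truncated correlations,
\begin{equation}\label{static}
e_C([q],[q'])=\Re\Big(\sum_{r\le0}\omega_C(\iota_+q_r;\xi^{q'})+\omega_C(\xi^q;\xi^{q'})+\sum_{r\ge1}\omega_C(q_r;\xi^{q'})\Big).
\end{equation}
\end{lemma}

\begin{proof}
Spin conservation and Sutherland's equation, respectively, give $\iota_-q-\iota_+q=(\alpha-1)\xi^q$. This means
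\begin{equation}\label{cocycle}
(\cE_C-1)q=(S-1)Y^q_C .
\end{equation}
Evaluating at $\zeta=1$ gives $[q]\in\cQ$, and differentiating there gives the first part of \eqref{root}. Summing $\iota_+q_r=q_r+\alpha^{r-1}\xi^q-\alpha^r\xi^q$ over $r\ge1$ gives \eqref{static}, since $\alpha$ is mixing. For $V_o(y)$ we have $L=R(0)(1+iy(h+\Delta)/\lambda)+O(y^2)$. Hence $\iota_+^{-1}\Sigma=\sigma^z_1-yj_1/\lambda+O(y^2)$, which gives the second part of \eqref{root}.

Let $j^q$ be the current of $q$, so that $i[H,q]=(1-S)j^q$. Apply $\tau_t-1$ to \eqref{cocycle} and cancel $S-1$, which is injective on $\Omega^\perp$. Up to a multiple of $\Omega$,
\[
(\tau_t-1)Y_C^q=(1-\cE_C)\int_0^t\tau_s(j^q)\,ds .
\]
At $\zeta=1$ the left side has norm at most $2\|[Y^q_C]\|$. Dividing by $t$ shows that $\Theta_C(1)$ fixes the time average of $[j^q]$. For the spin this gives $v\in\cQ$. The total energy current is conserved \cite{ZNP}, so for $q=h_1$ the right side vanishes at $\zeta=1$. Thus $X_C$ is time invariant.

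Let $C'$ be admissible. By the highest weight principle, $C\otimes C'\cong C'\otimes C$, by an isomorphism $g$ that is smooth in the spectral parameter of $C$. In both products form $-i\lambda L_1^{-1}\partial L_1$, differentiating only the factor $C$. After conjugation by $g$, the two operators differ by a multiple of $(\alpha-1)(g^{-1}\partial g)$. By \eqref{moller} their images in $\cK$ are $Y^h_C$ and $\cE_{C'}Y^h_C$. Therefore $\Theta_{C'}(1)X_C=X_C$.

To prove \eqref{kms}, differentiate $\omega_C(\Sigma)=\omega_C(\alpha^{-R}\Sigma)$ in $t$. By Duhamel's formula and mixing, the term from the derivative of the state tends to $0$ as $R\to\infty$. The other term gives
\[
-i\lambda\,\partial_t\omega_C(\Sigma)=\sum_{r\ge0}\omega_C([\alpha^r\xi,\Sigma]).
\]
Let $M_R=\sigma^z_1+\dots+\sigma^z_R$ with $R$ large. Then $-[\alpha^r\xi,M_R]$ equals $[\alpha^r\xi,\Sigma]$ for $r\ge0$, and vanishes for $r<0$. By the KMS condition and the continuity equation, its expectation is
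\[
i\int_0^\beta\omega_C\big(\alpha^r\xi\;\iota_-\tau_{is}(j_0-j_R)\big)\,ds .
\]
The term with $j_R$ vanishes as $R\to\infty$. Summing over $r\in\mathbb Z$ gives $i\int_0^\beta\langle X_C,\Theta_C(1)[\tau_{is}j]\rangle\,ds$. This equals $i\beta\langle X_C,[j]\rangle$ by the invariance of $X_C$.
\end{proof}

\subsection{Superharmonicity}

For $u\in\cQ$ and $|\eta|<w_a/2$ put
\[
E_a(x,\eta)=\tfrac12\,e_{C_a(x+i\eta)}(u),\qquad\text{so that}\qquad E_a(x,0)=e_{V_a(x)}(u).
\]

\begin{lemma}\label{Lharm}
$E_a$ is non-negative, harmonic and even in $\eta$.
\end{lemma}

\begin{proof}
Let $L$ be close to an admissible $L^0$. For $Y\in\cG_0\otimes\End C$ traceless on $C$, put $\Gamma_LY=(1-P_0)\lim_r\Phi^r(Y)$. By Lemma \ref{Lac}, $\Gamma_L$ and $T_L=\mathrm{ev}\circ\Gamma_L$ are bounded operators that depend holomorphically on $L$. For admissible $L$, (G4) shows that $\Gamma_L$ is an isomorphism onto the model space. With $L^\sharp=(L^*)^{-1}$, the operator
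\[
A(L)=T_L\,(\Gamma_{L^\sharp}^*\Gamma_L)^{-1}\,T_{L^\sharp}^*
\]
is therefore holomorphic near $L^0$, and it equals \eqref{flux} for admissible $L$. It is invariant under similarities of $C$, which multiply $\Gamma_L$ and $\Gamma_{L^\sharp}$ on the right by invertible factors that cancel.

Applied to $V_a(z_1)\otimes V_a(z_2)$ near $z_2=\bar z_1$, this shows that $E_a$ is real analytic in the whole strip. For real $z_1,z_2$, additivity gives $\langle u,Au\rangle=e_{V_a(z_1)}(u)+e_{V_a(z_2)}(u)$. This identity continues analytically to nearby complex $z_1,z_2$. So $E_a$ is harmonic and even near $\eta=0$, and hence everywhere.
\end{proof}

\begin{lemma}\label{Lfatou}
Let carriers $C_i$, each similar to an admissible one, converge to a carrier $C$ whose composition factors $C_\nu$ are similar to admissible ones. Put $n_\nu=\Lambda_{C_\nu}/\Lambda_C$. Then
\begin{align}
\liminf_ie_{C_i}(u)&\ge\sum_\nu n_\nu\,e_{C_\nu}(u)\qquad(u\in\cQ),\label{fatou}\\
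\lim_ie_{C_i}([q],[q'])&=\sum_\nu n_\nu\,e_{C_\nu}([q],[q'])+\operatorname{Cov}_n\big(\omega_{C_\nu}(\xi^q),\omega_{C_\nu}(\xi^{q'})\big),\label{cov}
\end{align}
where the covariance refers to the probability vector $(n_\nu)$.
\end{lemma}

\begin{proof}
For $f,g\in\AAA_{[1,r]}$ we have $\langle f,\cE_{C_i}g\rangle=\omega_{C_i}(U_r^{-1}f^*U_r\,g)$. So (I1) gives $\cE_{C_i}\to\sum n_\nu\cE_{C_\nu}$ weakly. Let $\|u\|=1$ and $\phi_C=\langle u,\Theta_Cu\rangle$. Then $\phi_{C_i}\to\sum n_\nu\phi_{C_\nu}$ pointwise in the open disc.

Each $\phi=\phi_{C_i}$ satisfies $|\phi|\le1$, $\phi(1)=1$ and $\phi'(1)=e_{C_i}(u)$. Julia's lemma states that $|1-\phi(t)|^2\le\phi'(1)(1-|\phi(t)|^2)\frac{1-t}{1+t}$ for $0<t<1$. Since $1-|\phi|^2\le2|1-\phi|$,
\[
e_{C_i}(u)\ge\frac{1+t}2\,\frac{|1-\phi_{C_i}(t)|}{1-t}.
\]
Letting $i\to\infty$ and then $t\to1$ gives \eqref{fatou}.

For \eqref{cov}, add $\omega_C(\xi^q)\omega_C(\xi^{q'})$ to \eqref{static} and multiply by $\Lambda_C$. The result is a series of functionals of type (I1), which converges locally uniformly by (G1) and (G2). It is therefore continuous and additive over composition factors.
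\end{proof}

For a family $U=(U_a)$ of functions on the strips, even in $\eta$, define
\begin{equation}
(\mathcal JU)_a(x)=\begin{cases}\frac{n_a}2\big(U_{a+b}(x,0)+U_{b'}(x,0)\big)+(1-n_a)\,U_b(x,\epsilon_a/2),&a\text{ not final},\\[2pt] n_aU_b(x,0)+(1-n_a)U_{b'}(x,0),&a\text{ final}.\end{cases}
\end{equation}
Let $\mathcal P$ be the Poisson integral in each strip, with the same data on both edges, and let $\cT=\mathcal{PJ}$. This is the transition operator of a Markov process: a planar Brownian motion runs until it exits its strip, and then jumps according to $\mathcal J$. The process is killed at the trivial nodes, where $E=0$.

From now on $u\in\cQ$ is odd. At a final node, Lemma \ref{Lcar}(c) then gives $E_a(x,\eta)=e_{N(x,\eta)}(u)$. A non-negative harmonic function has finite boundary values $E_a^*$ almost everywhere and dominates their Poisson integral. Lemmas \ref{Lcar}, \ref{Lharm} and \ref{Lfatou} therefore yield the key inequality
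\begin{equation}\label{super}
E\ \ge\ \cT E+\mathcal P\sigma,\qquad \sigma:=E^*-\mathcal JE\ \ge\ 0 .
\end{equation}

Let $\mu$ be the function $E$ for $u=M$. By \eqref{static} it is bounded and continuous on each closed strip, so \eqref{super} is an equality for it. By \eqref{cov} and flip symmetry, its defect $\sigma$ vanishes at non-final nodes. At a final node it is
\begin{equation}
\sigma^\mu=m^2n(1-n).
\end{equation}
If $\|W\|\le K$ for $V_a(x)$, then \eqref{static}, (G1), (G2) and (G4) give
\begin{equation}\label{mubound}
K^{-1}d^2-Kd\ \le\ \mu_a(x,0)\ \le\ Kd^2 .
\end{equation}

Let $F$ be the polarization of $E$ at $(u,M)$, so that $F^2\le E\mu$. We shall use the following observation repeatedly. \emph{A linear inequality for $E$ which is an equality for $\mu$ is an equality for $F$.} Indeed, apply it to $u+tM$: the terms in $t^2$ cancel and $t\in\RR$ is arbitrary. By \eqref{root},
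\begin{equation}\label{target}
\partial_yF_o(y,0)|_{y=0}=-\lambda^{-1}\Re\langle u,[j]\rangle,\qquad\text{which is $-\bar c/\lambda$ for $u=v$.}
\end{equation}

\subsection{Proof of point (i)}

Let $\Delta\ge1$ and $u=v$. On the central lines the equation $F=\cT F$ reads
\begin{equation}\label{tba}
F_d(x)=\frac12\int\frac{n_d(x')\,(F_{d+1}+F_{d-1})(x')}{\cosh\pi(x-x')}\,dx',\qquad F_1=0 .
\end{equation}
By \eqref{lax}, $\|W\|$ is bounded uniformly in $d$ and $x$, for $V_d(x)$ and for the one-dimensional factor in Lemma \ref{Lcar}(b). So \eqref{mubound} applies, and $n_d\le1-c_0/d^2$ for some $c_0>0$.

Complex conjugation fixes $H$, reverses $j$, and maps $V_d(x)$ to $V_d(-x)$. Thus $n_d$ is even and $F_d$ is odd. We may therefore restrict \eqref{tba} to $x,x'>0$, with the non-negative kernel $\operatorname{sech}\pi(x-x')-\operatorname{sech}\pi(x+x')$.

Iterate the equation until the index reaches $1$ or a large $R$. The remainder tends to zero by the Cauchy--Schwarz inequality, since $F^2\le E\mu$, $\cT E\le E$, and $\mu\le KR^2$ there. We get $F_2(y)=\int F_R\,dm_R$ for $y>0$, where $m_R\ge0$ and $\int E_R\,dm_R\le E_2(y)$. Hence
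\begin{equation}\label{FR}
F_2(y)^2\le KR^2E_2(y)\,|m_R| .
\end{equation}

To bound the mass $|m_R|$, replace $n_d$ by $1-c_0/d^2$. The $T$-th power of the odd kernel has mass $\int_{-y}^y(\operatorname{sech}\pi x)^{*T}dx\le Ky/\sqrt T$. Let $d_t$ be a simple random walk started at $2$, let $T$ be the time at which it hits $\{1,R\}$, and let $\chi$ be the indicator that $d_T=R$. By the Cauchy--Schwarz inequality,
\[
|m_R|\le Ky\,\Big(\mathbb E\,\chi\prod_{t<T}(1-c_0/d_t^2)\Big)^{1/2}\big(\mathbb E\,\chi\,T^{-1}\big)^{1/2}.
\]
The first expectation is $1/\psi_R$, where $\psi_1=0$, $\psi_2=1$ and $2\psi_d=(1-c_0/d^2)(\psi_{d+1}+\psi_{d-1})$. The second differences of $\psi$ are at least $2c_0(d-1)/d^2$, so $\psi_R/R\to\infty$. Next, $\mathbb E\,\chi(\cosh\kappa)^{-T}=\sinh\kappa/\sinh(R-1)\kappa$. Integrating this against $\tanh\kappa\,d\kappa$ shows that the second expectation is $O(R^{-3})$.

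Thus $|m_R|=o(R^{-2})$, and \eqref{FR} gives $F_2\equiv0$. By \eqref{target}, $\bar c=0$. \qed

\subsection{Proof of points (ii) and (iii)}

Let $\gamma=\pi l/m$. There are finitely many nodes, so the number of jumps and the total displacement of the process have exponential tails. Let $G_a(y,x)>0$ be the density in $x$ of the expected number of exits from strip $a$, for the process started at $(o,y,0)$. The first exit has the density $w_o^{-1}\operatorname{sech}(\pi(x-y)/w_o)$, so
\begin{equation}\label{harnack}
|\partial_yG_a|\le KG_a .
\end{equation}

Taking the determinant of \eqref{lax} gives, for $V_a(x)$,
\begin{equation}\label{trxi}
\tr\xi=-\frac{2\sin\gamma}d\,\frac{\sin\gamma\epsilon_a}{\cosh2\gamma x+\cos\gamma\epsilon_a},\qquad \int e^{i\kappa x}\tr\xi\,dx=-\frac{\pi\lambda}d\,\frac{\sinh(\kappa\epsilon_a/2)}{\sinh(\kappa\varpi/2)} .
\end{equation}
At the two trivial nodes, $\log\Lambda=-\beta\tr\xi$ exactly.

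\begin{lemma}\label{Lgreen}
Let $\varepsilon_a=\log(n_a/(1-n_a))$. At every non-trivial node,
\[
\pi\lambda\,G_a(0,x)=|\partial_\beta\varepsilon_a(x)|,\qquad \pi\lambda\beta\,\partial_yG_a(0,x)=\pm\partial_x\varepsilon_a(x),
\]
with a sign that does not depend on $x$.
\end{lemma}

\begin{proof}
Let $\sigma\in C_c^\infty(\RR)$ be a source at one node, and let $U=\sum_{r\ge0}\cT^r\mathcal P\sigma$. Let $\psi_a(x,\eta)=\frac12\partial\log\Lambda_{C_a(x+i\eta)}$, where $\partial$ is $\partial_\beta$ or $\partial_x$. Both families are harmonic, even in $\eta$, and exponentially decaying in $x$. Only $U$ vanishes at the trivial nodes. At a non-final node put
\[
\mathsf D_aU=U_{a+b}(x,0)+U_{b'}(x,0)-2U_b(x,\tfrac{\epsilon_a}2),\qquad \mathsf R_aU=2U_a(x,\tfrac{\epsilon_b}2)-2U_b(x,\tfrac{\epsilon_a}2).
\]
At the final node put $\mathsf D_aU=U_b(x,0)-U_{b'}(x,0)$ and $\mathsf R_aU=U_a(x,\frac{\epsilon_b}2)-U_{b'}(x,0)$. Lemma \ref{Lcar} and (I1) give $\mathsf R_a\psi=n_a\mathsf D_a\psi$ and $\mathsf D_a\psi=\partial\varepsilon_a$. On the other hand, $\mathsf R_aU-n_a\mathsf D_aU$ equals $2\sigma_a$ at a non-final node and $\sigma_a$ at the final one.

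Let hats now denote Fourier transforms on the central lines. Evaluation at height $\eta$ multiplies them by $\cosh\kappa\eta$. Define
\[
\mathbf y_a=\big(\cosh\tfrac{\kappa\epsilon_a}2,\ \hat U_a,\ \overline{\hat\psi_a}\big),\qquad \mathcal W(a,b,b')=\frac1{2\pi}\int\det(\mathbf y_a,\mathbf y_b,\mathbf y_{b'})\,d\kappa .
\]
The integral converges: the transforms at node $a$ decay at any rate below $w_a/2$, and by \eqref{euclid} each $|\epsilon|$ in the triple is less than the sum of the other two $w$'s.

The vector $\mathbf y_{a+b}+\mathbf y_{b'}-2\cosh(\kappa\epsilon_a/2)\mathbf y_b$ has first entry $0$, and its other entries come from $\mathsf D_aU$ and $\mathsf D_a\psi$. By Plancherel's theorem,
\[
\mathcal W(a,b,a+b)+\mathcal W(a,b,b')=\frac12\int(\mathsf D_aU\,\mathsf R_a\psi-\mathsf D_a\psi\,\mathsf R_aU)\,dx=-\int\sigma_a\,\partial\varepsilon_a\,dx .
\]
The first triple here is a permutation of the next triple along the path. At the final node, $\epsilon_a=0$ and $\epsilon_{b'}=-\epsilon_b$, so
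\[
\mathcal W(a,b,b')=\int(\mathsf R_aU\,\mathsf D_a\psi-\mathsf D_aU\,\mathsf R_a\psi)\,dx=\int\sigma_a\,\partial\varepsilon_a\,dx .
\]
Therefore $\mathcal W$ at the root is $\pm\int\sigma\,\partial\varepsilon_a$, with $a$ the node of the source.

At the root, $\epsilon_b-\epsilon_{b'}=\pm\varpi$. By \eqref{trxi}, $\mathcal W$ equals $\pm\pi\lambda U_o(0,0)$ if $\partial=\partial_\beta$, and $\pm\pi\lambda\beta\,\partial_yU_o(y,0)|_{y=0}$ if $\partial=\partial_x$. Since $U_o(y,0)=\int G_a(y,x)\sigma(x)\,dx$ and $\sigma$ is arbitrary, the lemma follows.
\end{proof}

We now drop the index of the final node. Iterating \eqref{super} gives $E_o(y,0)\ge\int G(y,x)\sigma(x)\,dx$, with equality for $\mu$. Hence
\begin{equation}\label{rep}
F_o(y,0)=\int G(y,x)\,\sigma(u,M)(x)\,dx,
\end{equation}
where $\sigma(u,M)$ is the polarized defect.

To compute this defect, fix $x$ and consider the form
\[
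\mathsf d_\eta=e_{N(x,\eta)}-n\,e_{V_b(x)}-(1-n)\,e_{V_{b'}(x)}\qquad\text{as }\eta\to\epsilon_b/2 .
\]
By \eqref{fatou} its lower limit is non-negative on $\cQ$. The means of $\Sigma$ in the two composition factors differ by $m$. By (I3), those of $\xi$ differ by $-\partial_\beta\varepsilon$. So \eqref{cov} gives $\mathsf d_\eta(u_0)\to0$ for $u_0=\partial_\beta\varepsilon\,M+m[h]$.

For almost every $x$, $\mathsf d_\eta(u)$ has a finite limit. Positivity on $u+tu_0$ for all $t$ then forces $\mathsf d_\eta(u,u_0)\to0$. Also $e_{V_b}(u,[h])=e_{V_{b'}}(u,[h])=0$ by flip symmetry. Using \eqref{root}, we obtain
\begin{equation}\label{rankone}
\partial_\beta\varepsilon\;\sigma(u,M)=-m\lim_{\eta\to\epsilon_b/2}\Re\langle u,X_{N(x,\eta)}\rangle\qquad\text{for almost every }x .
\end{equation}
Note that $\partial_\beta\varepsilon\ne0$ by Lemma \ref{Lgreen}.

The closed real span of the vectors $X_{N(x,\eta)}=[Y_{x,\eta}]$ lies in $\cQ$, is flip invariant, and consists of time-invariant vectors. Let $u$ be the component of $v$ orthogonal to it. This is an odd, time-invariant vector of $\cQ$. By \eqref{rankone} and \eqref{rep}, $F_o(y,0)\equiv0$. By \eqref{target}, $\|u\|^2=\Re\langle u,[j]\rangle=0$. This proves point (ii).

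Now take $u=v$ and $\beta\ne0$. At $\eta=\epsilon_b/2$ we have $\omega_N(\Sigma)=mn-k$. Since $\langle v,X_N\rangle=\langle[j],X_N\rangle$, equations \eqref{kms} and \eqref{rankone} give
\[
\sigma(v,M)=\frac{\lambda m^2\,\partial_xn}{\beta\,\partial_\beta\varepsilon}.
\]
Insert this into \eqref{rep}, differentiate at $y=0$ using \eqref{harnack}, and apply \eqref{target} and Lemma \ref{Lgreen}. The result is \eqref{formula}, which can also be written as
\begin{equation}\label{fisher}
\bar c=\lambda^2\int\frac{(\partial_yG(0,x))^2}{G(0,x)}\,\sigma^\mu(x)\,dx .
\end{equation}

Finally, let $\beta=0$. We have $\sigma(v,M)^2\le\sigma(v,v)\,\sigma^\mu$ and $\int G(0,x)\sigma(v,v)\,dx\le\|v\|^2=\bar c$. The Cauchy--Schwarz inequality in \eqref{rep} then gives ``$\le$'' in \eqref{fisher}. Here $G(y,x)=G(0,x-y)$, so the right side of \eqref{fisher} is the expression stated in the theorem. The opposite inequality follows from \eqref{formula} as $\beta\to0$, by Fatou's lemma and upper semicontinuity. This proves point (iii). \qed

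\begin{remark}
Formula \eqref{formula} has the form of Zotos's Bethe ansatz expression \cite{Zotos}, as written in \cite{Urichuk}, where the role of $n/(1-n)$ is played by a ratio of quantum transfer matrix eigenvalues. Here $n$ is defined directly by two impurity partition functions.
\end{remark}

\section{Generalization to incommensurate anisotropies}\label{S4}

\begin{theorem}\label{T2}
Let $\beta\in\RR$ and $\gamma\in(0,\pi)$. Then $\bar c>0$. If $\gamma/\pi$ is irrational, then $\bar c(\gamma)=\lim\bar c(\gamma')$ as $\gamma'\to\gamma$ through rational multiples of $\pi$.
\end{theorem}

\begin{proof}
All constants below are uniform for $\gamma$ in a compact subset of $(0,\pi)$ and for bounded $\beta$. For $V_a(x)$ we have $|\mathsf c|^2=(\cosh2\gamma x+\cos\gamma\epsilon_a)/(2\sin^2\gamma)$, so $\|W\|\le K$ and \eqref{mubound} holds. By $\mu=\cT\mu$ and induction, its upper bound extends to the whole of every non-final strip. A superscript $0$ refers to $\beta=0$, where $\mu^0_a=(d^2-1)/3$. Put $k_*=\min(k,k')$.

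\emph{Step 1: number of visits.} Whatever the weights, the dimension of the current node is a supermartingale for the process. So is its minimum with a given $d$, and this minimum loses at least $k_*/2$ on average at each exit from strip $a$. The expected number of these exits is therefore at most $2d/k_*$, from any starting point.

From the root, the node $a$ is first reached on its central line. Since $\mu\ge\cT\mu$, this happens with probability at most $K/d^2$, by \eqref{mubound}. In the commensurate case we get $\int G_a(0,x)\,dx\le K/(dk_*)$.

\emph{Step 2: the weights.} By Lemma \ref{Lgreen} and \eqref{harnack}, $|\partial_x\varepsilon_a|\le K|\beta|G_a(0,\cdot)$. By (I4), $n_a\to n_a^0$ at infinity. Hence
\begin{equation}\label{weights}
|n_a-n_a^0|\le K|\beta|\,\frac{n_a^0(1-n_a^0)}{dk_*}.
\end{equation}
By continuity in $\gamma$ this holds in the incommensurate case as well. Define
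\[
t_a=\frac d{k_*}\Big(w_a^2+\frac{n_a^0(1-n^0_a)}{dk_*}\Big),\qquad \delta_a=\sum_{a'}t_{a'}\min\Big(1,\frac{\mu^0_{a'}}{\mu^0_a}\Big).
\]

Consider a maximal run of nodes with the same parent $b$. Along it $w_a$ is constant, $d$ grows in steps of $k$, and $dw_a\le\varpi$ by \eqref{euclid}. The first node of the run, and a final node, have $t_a\le K/k$. The others have $k\le k'$ and $t_a\le\varpi w_a/k+d^{-2}$. So the run contributes at most $K/k$ to $\sum t_a$. The values of $k$ in successive runs grow at least like Fibonacci numbers. Thus $\sum t_a\le K$. Moreover, $\delta_a\to0$ along the path of an incommensurate $\gamma$, uniformly over all $\gamma'$ whose path contains $a$.

\emph{Step 3: comparison with $\beta=0$.} Let $|g|\le1$. Let $U$ be the expected payoff of the process for one of two rules:
\begin{itemize}
\item stop on first reaching a node $a'$ of large dimension, and receive $\mu^0_{a'}g(x)$;
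\item receive $kk'g(x)$ at each exit from the final strip.
\end{itemize}
By \eqref{mubound} and \eqref{weights}, $|U|\le K\mu$ in both cases. Use the identity $U-U^0=\sum_r(\cT^0)^r(\cT-\cT^0)U$. At $\beta=0$, a node $a''$ is reached from $a$ with probability at most $\min(1,\mu^0_a/\mu^0_{a''})$. Steps 1 and 2 then give
\begin{equation}\label{duhamel}
|U_a(x,0)-U^0_a(x,0)|\le K|\beta|\,\delta_a\,\mu_a^0 .
\end{equation}

At $\beta=0$ the process is translation invariant in $x$. So $U^0_a/\mu_a^0$ is the convolution of $g$ with a symmetric probability measure, which we call $P_{a,a'}$ for the first rule and $P_{a,\infty}$ for the second. The Markov property gives $P_{a,\infty}=P_{a,a'}*P_{a',\infty}$. A Brownian motion exits strip $a''$ in mean time at most $w_{a''}^2/4$, so the same count of visits bounds the variances by $K\delta_a$.

By \eqref{weights}, $\sigma^\mu/kk'=1+O(|\beta|/m)$. Taking $g$ proportional to $\sigma^\mu$ in \eqref{duhamel} gives $\mu_a(x,0)/\mu_a^0=1+O(\delta_a)+O(1/m)$. By continuity, the same holds without the last term for incommensurate $\gamma$.

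\emph{Step 4: the limit.} Let $\gamma/\pi$ be irrational. Let $H_a(y,x)$ be the density of the first arrival at $a$ from $(o,y,0)$. It also obeys \eqref{harnack}. Iterating \eqref{super} gives $E_o(y,0)\ge\int H_a(y,x)E_a(x,0)\,dx$, with equality for $\mu$ and hence for $F$. For $u=v$, \eqref{target} and the Cauchy--Schwarz inequality give
\begin{equation}\label{upper}
\bar c(\gamma)\le\lambda^2\int\frac{(\partial_yH_a(0,x))^2}{H_a(0,x)}\,\mu_a(x,0)\,dx\qquad\text{for every }a .
\end{equation}

Put $\mathbf h_a=\mu_a^0\,(H_a,\partial_yH_a)(0,\cdot)$. Let primes refer to a commensurate $\gamma'$ near $\gamma$, and let $\mathbf g'$ be the pair $kk'(G,\partial_yG)(0,\cdot)$ for its final node. Let $a_0$ be a node of large dimension preceding $a$. Decompose the process at its first arrival at $a_0$. By \eqref{duhamel},
\[
\|\mathbf h_a-\mathbf h_{a_0}*P_{a_0,a}\|_1\le K\delta_{a_0},\qquad \|\mathbf g'-\mathbf h'_{a_0}*P'_{a_0,a}*P'_{a,\infty}\|_1\le K\delta'_{a_0}.
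\]
As $\gamma'\to\gamma$, $\mathbf h'_{a_0}\to\mathbf h_{a_0}$ in $L^1$ and $P'_{a_0,a}\to P_{a_0,a}$, since these involve only finitely many strips. The variance of $P'_{a,\infty}$ is at most $K\delta'_a$, and translations are continuous in $L^1$. Let $\gamma'\to\gamma$, then $a\to\infty$, then $a_0\to\infty$. We obtain
\[
\lim_{a\to\infty}\limsup_{\gamma'\to\gamma}\|\mathbf g'-\mathbf h_a\|_1=0 .
\]

The function $(s,s')\mapsto s'^2/s$ is Lipschitz on the cone $|s'|\le Ks$. Comparing \eqref{upper} with \eqref{fisher} therefore gives $\bar c(\gamma)\le\liminf\bar c(\gamma')$. Upper semicontinuity gives $\bar c(\gamma)\ge\limsup\bar c(\gamma')$.

\emph{Step 5: positivity.} It suffices to find a lower bound in the commensurate case that is uniform in $m$. For $\beta=0$ it follows from \eqref{fractal} below, so let $\beta\neq0$. Put $Q_\beta=G(0,\cdot)\,\sigma^\mu$. By Lemma \ref{Lgreen}, $m^2|\partial_\beta n|=\pi\lambda Q_\beta$, and $\int Q_\beta=\mu_o(0,0)\le K$. By \eqref{trxi},
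\begin{equation}\label{Q0}
Q_0(x)=\frac{\gamma m}\pi\,\frac{\sin(\pi/m)}{\cosh2\gamma x+\cos(\pi/m)} .
\end{equation}
By \eqref{duhamel} at the root, $\|Q_{\beta'}-Q_0\|_1\le K|\beta'|$. So $\int_0^1Q_{\beta'}\,dx\ge K^{-1}$ for $|\beta'|\le K^{-1}$.

The weight $n$ is monotone in $\beta$, and equals $n^0$ both at $\beta=0$ and at $x=\infty$. Hence
\[
m^2\int|\partial_xn|\,dx\ \ge\ m^2\int_0^1|n-n^0|\,dx\ \ge\ K^{-1}\min(|\beta|,1).
\]
Applying the Cauchy--Schwarz inequality in \eqref{formula}, we get $\bar c\ge K^{-1}\min(1,\beta^{-2})$.
\end{proof}

\section{Examples}\label{S5}

At infinite temperature, \eqref{fisher} reads $\bar c=\lambda^2\int Q_0'^2/Q_0$, with $Q_0$ given by \eqref{Q0}. Substitute $\tan\frac p2=\tan\frac\pi{2m}\tanh\gamma x$. Then $Q_0\,dx$ becomes the uniform distribution on $|p|<\pi/m$, and $Q_0'/Q_0=-2\gamma\sin p/\sin(\pi/m)$. Theorems \ref{T1} and \ref{T2} give
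\begin{equation}\label{fractal}
\frac{\bar c}{c(0)}\bigg|_{\beta=0}=\begin{cases}\dfrac{\sin^2(\pi l/m)}{\sin^2(\pi/m)}\Big(1-\dfrac m{2\pi}\sin\dfrac{2\pi}m\Big),&\Delta=\cos(\pi l/m)\in(-1,1),\\[10pt] \frac23(1-\Delta^2),&\text{all other }\Delta\in(-1,1),\\[4pt] 0,&|\Delta|\ge1,\end{cases}
\end{equation}
where $c(0)=8$. The first line is the lower bound $D_K$ of \cite{PI}, so their conjecture holds. It is strictly larger than $\frac23(1-\Delta^2)$, and the difference tends to zero as $m\to\infty$. The function \eqref{fractal} is therefore discontinuous exactly at the commensurate points of $(-1,1)$.

As a check at finite temperature, take $\Delta=0$. The root is then final, and \eqref{trxi} gives $\varepsilon=\pm4\beta\cos p$, with $\cos p=\operatorname{sech}\pi x$. Formula \eqref{formula} becomes
\[
\bar c=\frac{64}\pi\int_{-\pi/2}^{\pi/2}\frac{\sin^2p\;dp}{4\cosh^2(2\beta\cos p)} .
\]
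This is the variance per site of the conserved free-fermion current, as it should be.

\section{Discussion}\label{S6}

\subsection{On the linear response Drude weight}

The canonical Drude weight of \cite{IP} involves the time averages of $c(t+is)$ for $0\le s\le\beta$. The function $c$ is positive definite, and it is entire by (G1). Its spectral measure therefore has all exponential moments, and each of these averages equals the mass $\bar c$ of the atom at frequency zero. The canonical and thermal Drude weights thus coincide without a mixing hypothesis, and Theorems \ref{T1} and \ref{T2} apply to both.

\subsection{General remarks}

The charges in Theorem \ref{T1} are logarithmic derivatives of transfer matrices with the $m$-dimensional auxiliary spaces used in \cite{PI,Periodic}. They are quasi-local in the thermal norm $\|\cdot\|_\omega$. This is weaker than the operator norm condition of \cite{IP}, and it is all that \eqref{mazur} needs.

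We have proved completeness of these charges only for the spin current in zero field. At incommensurate anisotropies the Drude weight is obtained as a limit of saturated Mazur bounds, and we do not exhibit a family of charges at the limiting point. Finally, the method gives no rate for the convergence of the time averages. In particular, it does not distinguish diffusion for $|\Delta|>1$ from the superdiffusion expected at $|\Delta|=1$.

\end{document}
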